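\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\tO}{\widetilde O}

\title{Approximate symmetric submodular minimization\\ with an almost linear number of queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of evaluation queries needed to find a non-trivial minimum of a symmetric submodular function on $n$ elements. For cut functions of graphs $\tO(n)$ queries suffice. For general functions the best bound in the literature is $\tO(n^2)$, even if a constant-factor approximation is allowed.

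We give a randomized algorithm that finds a $(1+\eps)$-approximate minimum of \emph{every} nonnegative symmetric submodular function with $n^{1+o(1)}$ queries, for any $\eps\ge n^{-o(1)}$. The bound does not depend on the values of the function, which may be arbitrary reals, and its exponent is optimal. For integer-valued functions with minimum $n^{o(1)}$ we obtain an exact minimizer with $n^{1+o(1)}$ queries.

Symmetric submodular functions have no edges to sample, and cut sparsifiers for them cannot be learned with polynomially many queries. We use instead an overlapping form of star contraction. It produces $n^{1+o(1)}$ sets such that, unless an approximate minimum has already been found, a minimizer is a union of $n^{o(1)}$ of them. A local cutting-plane method then searches these unions.
\end{abstract}

\section{Introduction and contribution}

Let $V$ be a set of $n$ elements. A function $f:2^V\to\R$ is \emph{submodular} if $f(S)+f(T)\ge f(S\cap T)+f(S\cup T)$ for all $S,T$, and \emph{symmetric} if $f(S)=f(\bar S)$ for all $S$, where $\bar S=V\setminus S$. We normalize a symmetric submodular function by $f(\emptyset)=0$, which makes it nonnegative.\footnote{If $f(\emptyset)>0$, a multiplicative approximation for $f-f(\emptyset)$ is also one for $f$.} We call a nonempty proper subset of $V$ a \emph{cut}, and write $\lambda=\lambda(f)$ for the least value of a cut. Symmetric submodular function minimization (sym-SFM) asks for a cut of value $\lambda$, given an oracle that evaluates $f$.

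This problem includes global minimum cut in weighted graphs and hypergraphs. More generally, every submodular $h$ gives an instance $f(S)=h(S)+h(\bar S)-h(V)-h(\emptyset)$. For a matroid rank function $h$ this is the connectivity function of the matroid. For entropy it is the mutual information between two groups of random variables.

Queyranne \cite{Que98} solves sym-SFM with $O(n^3)$ queries; see \cite{IK26,FW26} for recent variants with the same bound. The isolating cut lemma \cite{LP20} gives a randomized reduction to general submodular minimization with polylogarithmic overhead \cite{CQ21,MN21}. Together with the $O(n^2\log n)$-query algorithm of Jiang \cite{Jia21}, or the recent polynomial-time algorithm of Ene and Nguyen \cite{EN26}, it solves sym-SFM with $\tO(n^2)$ queries. We know of no subquadratic bound in the literature for any constant approximation factor. Stochastic gradient methods achieve \emph{additive} error $\delta\max|f|$ with $\tO(n/\delta^2)$ queries \cite{CLSW17,ALS20}, but already for the complete graph $\lambda$ is only an $O(1/n)$ fraction of $\max |f|$.

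Much more is known for graphs. Rubinstein, Schramm, and Weinberg \cite{RSW18} find a minimum cut of a simple graph with $\tO(n)$ cut queries, and Mukhopadhyay and Nanongkai \cite{MN20} do so for weighted graphs. Apers, Efron, Gawrychowski, Lee, Mukhopadhyay, and Nanongkai \cite{AEG22} introduced star contraction and reduced the bound for simple graphs to $O(n)$. See \cite{Lee26} for recent work on deterministic algorithms and certificates.

A main motivation for this line of work is the query complexity of sym-SFM itself. Is the near-linear bound special to graphs, or does it follow from symmetry and submodularity? There is a reason to suspect the former. The graph algorithms rely on sampling edges, often to build a cut sparsifier. For general symmetric submodular functions, Svitkina and Fleischer \cite{SF11} show that polynomially many queries cannot approximate the sparsest cut within a factor $o(\sqrt{n/\log n})$. In particular no cut sparsifier can be learned.

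We show that symmetry and submodularity nevertheless suffice, up to a factor $1+\eps$ in the value.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $\eps\in(0,1]$ and evaluation access to a symmetric submodular $f:2^V\to\R$ with $f(\emptyset)=0$, makes
\[
n\cdot 2^{O\left(\sqrt{\log n\,\cdot\,\log(\eps^{-1}\log n)}\right)}
\]
queries and with probability at least $1-1/n$ outputs a cut of value at most $(1+\eps)\lambda(f)$.
\end{theorem}

The bound is $n^{1+o(1)}$ whenever $\eps\ge n^{-o(1)}$. For every $\gamma\in(0,1]$ and every $\eps$ it is at most $n^{1+\gamma}(\eps^{-1}\log n)^{O(1/\gamma)}$. Any multiplicative approximation decides whether a graph is connected, which takes $\Omega(n/\log n)$ cut queries \cite{BFS86,AEG22}. Thus the randomized query complexity of approximate sym-SFM is $n^{1\pm o(1)}$.

\begin{corollary}\label{cor:exact}
If $f$ is integer-valued, then with probability at least $1-2/n$ an exact minimum cut can be found within $n\cdot 2^{O(\sqrt{\log n\cdot\log((\lambda+1)\log n)})}$ queries. This is $n^{1+o(1)}$ when $\lambda\le n^{o(1)}$, however large the other values of $f$ are.
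\end{corollary}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|c|c|}
\hline
Function & Guarantee & Previous work & This paper\\
\hline
Simple graph & exact & $O(n)$ \cite{AEG22} & \\
Weighted graph & exact & $\tO(n)$ \cite{MN20} & \\
\hline
Symmetric submodular & $1+\eps$, \ $\eps\ge n^{-o(1)}$ & $\tO(n^2)$ & $n^{1+o(1)}$\\
Symmetric submodular, integer-valued & exact, $\lambda\le n^{o(1)}$ & $\tO(n^2)$ & $n^{1+o(1)}$\\
\hline
\end{tabular}
\caption{Randomized query upper bounds. The $\tO(n^2)$ entries combine \cite{Jia21} with \cite{CQ21,MN21}. The lower bound $\Omega(n/\log n)$ applies to every row.}
\end{table}

Apers et al.\ ruled out edge connectivity of simple graphs as a source of superlinear randomized lower bounds for sym-SFM. Theorem~\ref{thm:main} rules out a randomized $n^{1+\Omega(1)}$ lower bound from \emph{any} family of functions in which non-minimum cuts exceed the minimum by a factor $1+n^{-o(1)}$.

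The result has two limitations. It does not give an almost-linear bound for exact minimization when $\lambda$ is large and other cuts have nearly the same value. It also bounds only the number of queries: the computation between queries enumerates $\exp(n^{o(1)})$ sets for constant $\eps$.

\section{Technical overview}

Suppose we know a threshold $\tau$ such that some cut $S^*$ has value at most $\tau$. We want a cut of value at most $(1+\eps)\tau$, so we may assume that every cut we query has larger value. A set is \emph{pure} if it lies on one side of $S^*$, and \emph{mixed} otherwise.

\subsection{Neighbors without edges}

Fix an ordering of $V$ and a set $X$. As the elements outside $X$ are added in order, the marginal value of $X$ falls from $f(X)$ to $-f(X)$. We regard the decrease caused by an element $t$ as the weight of $t$ as a neighbor of $X$. If $X$ is pure, the other side of $S^*$ carries weight at most $2\tau$, out of a total above $2(1+\eps)\tau$. Weights of intervals are cheap to compute, so neighbors can be sampled. These weights are differences of greedy vectors, and we take the idea of sampling such differences through interval sums from \cite{CLSW17,ALS20}.

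In a graph, the crossing weights of disjoint pure sets add up to $O(\tau)$. This is why star contraction makes few mistakes, and it fails for general functions. Consider the function that equals $1$ on every cut. Almost every singleton has the same two neighbors, the first and last elements of the ordering, so a single center attracts elements from both sides.

We prove two substitutes. If the sets sample with shared randomness, then all their mistakes occur at a few \emph{centers}. Moreover, an $\Omega(\eps)$ fraction of the samples of each set fall into classes that contain no mistaken sample.

\subsection{Overlapping star contraction}

We merge sets in phases, as in Bor\r{u}vka's algorithm. If the sampled neighbors contain a large matching, we merge along it, and each bad center causes at most one wrong merge. Otherwise the samples of the unmatched sets lie in a small number of matched sets. We then attach each unmatched set to \emph{all} of its samples, because we cannot tell which sample is correct. The sets now overlap. Such a phase reduces the number of sets by a large factor, so it occurs only a few times and the overlap stays small.

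The outcome plays the role of the trees in Karger's minimum cut algorithm \cite{Kar00}. Say that $S$ \emph{splits} a set $A$ if $A$ meets both $S$ and $\bar S$.

\begin{definition}\label{def:respect}
Let $\A$ be a family of nonempty subsets of $V$. A set $S$ \emph{$k$-respects} $\A$ if $S$ splits at most $k$ members of $\A$, and $V$ is the union of at most $k$ members that $S$ does not split.
\end{definition}

For constant $\eps$ we obtain a family of size $n^{1+o(1)}$ that $S^*$ $k$-respects, with $k=n^{o(1)}$.

\subsection{Searching the respecting cuts}

At most $(2|\A|)^k$ sets $k$-respect $\A$, since such a set is determined by $k$ members and their sides. We eliminate a fraction of these candidates at a time, using a subgradient at their average. Two difficulties remain.

First, this works only if typical candidates have value not much larger than $\tau$. A candidate of much larger value reveals two members of $\A$ that cannot lie on opposite sides of $S^*$. An argument from the theory of fault-tolerant spanners \cite{BP19} shows that this happens only $O(k|\A|)$ times.

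Second, the subgradient step needs an element of $S^*$. If $|S^*|\approx z$ we must try about $n/z$ elements, so each try can afford only about $z$ queries. Symmetry lets us truncate the subgradient to about $z$ entries and compute only those.

\subsection{Open questions}
\begin{itemize}
\item Can exact sym-SFM be solved with $n^{1+o(1)}$ queries? Our proof uses the gap $\eps$ in Lemmas~\ref{lem:sample} and~\ref{lem:separate}.
\item Can Theorem~\ref{thm:main} be achieved in polynomial time, or with $\tO(n)$ queries for constant $\eps$?
\item Is there a deterministic almost-linear approximation algorithm?
\end{itemize}

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and proves the basic properties of neighbor weights. Section~\ref{sec:sample} gives the sampling procedure, and Section~\ref{sec:star} analyzes overlapping star contraction. Section~\ref{sec:search} gives the search procedure and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:exact}.

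\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We write $\log$ for the base-$2$ logarithm and $y(S)=\sum_{v\in S}y(v)$ for $y\in\R^V$. For $t\notin C$ let $\partial_t(C)=f(C\cup\{t\})-f(C)$. By submodularity this is non-increasing in $C$. For pairwise disjoint $A,B,C$ let
\[
I(A;B\mid C)=f(A\cup C)+f(B\cup C)-f(A\cup B\cup C)-f(C)\ \ge 0 .
\]
This is symmetric in $A$ and $B$. For pairwise disjoint arguments it satisfies
\begin{equation}\label{eq:chain}
I(A;B\cup B'\mid C)=I(A;B\mid C)+I(A;B'\mid C\cup B),\qquad I(S;\bar S\mid\emptyset)=2f(S).
\end{equation}
Given an ordering of $V$, let $P_t$ be the set of elements before $t$. An \emph{interval} is a set of consecutive elements.

\paragraph{Useful facts.}
We use three standard results.
\begin{enumerate}
\item[(F1)] The \emph{greedy vector} $g(t)=\partial_t(P_t)$ of an ordering satisfies $g(S)\le f(S)$ for all $S$, with equality when $S$ is a prefix \cite{Edm70}.
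\item[(F2)] Halfspaces in $\R^r$ cut out at most $(m+1)^{r+1}$ subsets of any $m$ points \cite{VC71,Sau72}.
\item[(F3)] The frequency of an event in $\ell$ independent trials differs from its probability by more than $\delta$ with probability at most $2e^{-2\delta^2\ell}$ (Hoeffding's inequality).
\end{enumerate}

\paragraph{Parameters.}
We may assume $n\ge16$. Let
\[
L=\lceil\eps^{-1}\log n\rceil,\qquad Q=2^{\sqrt{\log n\log L}},\qquad D=\Big\lceil\sqrt{\log n/\log L}\Big\rceil,\qquad K=\lceil n^{1/D}\rceil .
\]
The bound in Theorem~\ref{thm:main} is $nQ^{O(1)}$. If $L>n$ then $Q>n$ and Queyranne's $O(n^3)$-query algorithm meets this bound. We therefore assume $L\le n$. Then $4\le L\le Q$, $2\le K\le 2Q$, $D\le\log n$, and $L^D\le Q^2$.

\paragraph{The threshold.}
Until the proof of Theorem~\ref{thm:main} we fix $\tau>0$ and call a cut \emph{good} if its value is at most $(1+\eps)\tau$. The computation for $\tau$ halts successfully as soon as it queries a good cut. For the analysis we fix a cut $S^*$ with $f(S^*)\le\tau$. Its \emph{sides} are $S^*$ and $\overline{S^*}$. A set is \emph{mixed} if $S^*$ splits it, and \emph{pure} otherwise. All query bounds hold whether or not such an $S^*$ exists.

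\subsection{Neighbor vectors}

\begin{definition}
For an ordering of $V$ and a set $X$, the \emph{neighbor vector} $d_X\in\R_{\ge0}^V$ is zero on $X$, and for $t\notin X$ it is
\[
d_X(t)=I(X;\{t\}\mid P_t\setminus X)=\partial_t(P_t\setminus X)-\partial_t(P_t\cup X).
\]
\end{definition}
For the cut function of a graph, $d_X(t)$ is twice the weight of the edges between $X$ and $t$.

\begin{proposition}\label{prop:basic}
The following hold for every ordering.
\begin{enumerate}
\item If $U$ is an interval and $P$ is the set of elements before it, then $d_X(U)=I(X;U\setminus X\mid P\setminus X)$. Hence $d_X(U)$ can be computed with four queries, and $d_X(V)=2f(X)$.
\item If $X\subseteq Y$ and $t\notin Y$, then $d_X(t)\le d_Y(t)$.
\item If $X\subseteq S$, then $d_X(\bar S)\le 2f(S)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Item~1 follows by repeated use of \eqref{eq:chain}. Item~2 holds because $\partial_t$ is non-increasing. For item~3, we have $d_X(\bar S)\le d_S(\bar S)=2f(S)$.
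\end{proof}

Item~3 gives each side of a cut its own budget of $2f(S)$. The next lemma shows that sets within one interval share a single budget. We need this factor of two to reach the ratio $1+\eps$.

\begin{lemma}\label{lem:window}
Let $U$ be an interval and $S\subseteq V$. For $t\notin U$ let $\beta_U(t)=d_{U\setminus S}(t)$ if $t\in S$, and $\beta_U(t)=d_{U\cap S}(t)$ if $t\notin S$. Then $\sum_{t\notin U}\beta_U(t)\le 2f(S)$.
\end{lemma}
\begin{proof}
For an interval $W$ preceded by the set $P$, let $\Lambda(W)=I(W\cap S;W\setminus S\mid P)$. Then $\Lambda(V)=2f(S)$ and $\Lambda(U)\ge0$. Shrink $V$ to $U$ by deleting one end element at a time. Suppose we delete $t$ from $W$. Let $Y$ be the part of $W$ on the other side of $S$ from $t$, and let $Z=W\setminus(Y\cup\{t\})$. By \eqref{eq:chain},
\[
\Lambda(W)=I(Y;\{t\}\mid P)+I(Y;Z\mid P\cup\{t\})=I(Y;\{t\}\mid P\cup Z)+I(Y;Z\mid P).
\]
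Use the first expression if $t$ is the first element of $W$, and the second if it is the last. In both cases $\Lambda(W)=d_Y(t)+\Lambda(W\setminus\{t\})$. Since $U\subseteq W$, Proposition~\ref{prop:basic}(2) gives $d_Y(t)\ge\beta_U(t)$. Summing over the deleted elements proves the lemma.
\end{proof}

Neighbor vectors also give a coarse estimate of $\lambda$, which we will use to choose $\tau$.

\begin{lemma}\label{lem:coarse}
A deterministic algorithm finds a cut of value at most $2n\lambda$ with $O(n\log n)$ queries.
\end{lemma}
\begin{proof}
Fix an ordering and start from the partition into singletons. While there are at least two parts, perform the following round. Query every part $X$, and stop if $f(X)=0$. By bisecting the ordering and keeping the half of larger $d_X$-weight, find $t$ with $d_X(t)\ge 2f(X)/2^{\lceil\log n\rceil}\ge f(X)/n$. Then merge every part with the part containing its chosen element. Output the queried part of least value.

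The number of parts at least halves in each round, which gives the query bound. Fix a minimum cut. If we never stop early, then in some round a part $X$ on one side of this cut chooses an element $t$ on the other side. Proposition~\ref{prop:basic}(3) gives $f(X)/n\le d_X(t)\le2\lambda$.
\end{proof}

\section{Sampling neighbors}\label{sec:sample}

\subsection{Walks with shared randomness}

We use a tree version of correlated sampling, a technique that goes back to \cite{Bro97,KT02}. Fix an ordering and place $V$, in order, at the first $n$ leaves of the complete $K$-ary tree of depth $D$. For a node $u$, let $d_X(u)$ be the $d_X$-weight of the interval of elements below $u$. Give every node $u$ other than the root an independent exponential random variable $\xi_u$ of mean $1$. All sets use these same labels.

The \emph{walk} of a set $X$ with $f(X)>0$ starts at the root. At an internal node $w$ it computes $p_u=d_X(u)/d_X(w)$ for each child $u$, and finds the child minimizing $\xi_u/p_u$. If the minimum exceeds $\log n$ the walk fails. Otherwise it moves to that child. A walk takes $O(KD)$ queries.

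\begin{lemma}\label{lem:walk}
Fix an ordering.
\begin{enumerate}
\item The walk of $X$ ends at $t$ with probability at least $d_X(t)/(4f(X))$.
\item Let $B$ be the set of elements $t$ at which the walk of some pure set $X$ ends, where $f(X)\ge\tau$ and $X$ lies on the side opposite to $t$. Then $\E|B|\le4(\log n)^{2D}$.
\end{enumerate}
\end{lemma}
\begin{proof}
At each step the variables $\xi_u/p_u$ are independent exponentials with rates $p_u$ summing to $1$. So the minimizer is $u$ with probability $p_u$, and the minimum is an independent exponential of mean $1$. The product of the $p_u$ along the path to $t$ is $d_X(t)/(2f(X))$. Item~1 follows because $(1-e^{-\log n})^D\ge1-D/n\ge1/2$.

For item~2, let $\Pi_t$ be the product of the $D$ labels on the path to $t$, and let
\[
a_t=(\log n)^D\,\frac{d_{S^*}(t)+d_{\overline{S^*}}(t)}{2\tau},\qquad\text{so that}\qquad\sum_t a_t\le2(\log n)^D .
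\]
If the walk of $X$ ends at $t$, then $\Pi_t\le(\log n)^Dd_X(t)/(2f(X))$. By Proposition~\ref{prop:basic}(2), every $t\in B$ therefore has $\Pi_t\le a_t$. Put $p=1-1/\log n$. We have $\E[\xi_u^{-p}]=\Gamma(1-p)\le1/(1-p)=\log n$. Markov's inequality for $\Pi_t^{-p}$ gives $\Pr[\Pi_t\le a_t]\le a_t^p(\log n)^D$. By concavity,
\[
\E|B|\le(\log n)^D\sum_ta_t^p\le(\log n)^D\,n^{1-p}\Big(\sum_ta_t\Big)^p\le4(\log n)^{2D}.\qedhere
\]
\end{proof}

\subsection{Sound classes}

Let $q=\lceil8/\eps\rceil$ and $J=\lceil64\eps^{-1}\ln n\rceil$. Since $J=O(L)$, we have $(J+1)^D=Q^{O(1)}$. Define the \emph{levels} $h_i=\frac{\eps\tau}{3n}(1+\eps/3)^i$ for $i=0,1,\dots$, up to and including the first that exceeds $2\tau$. There are $O(\eps^{-1}\log n)$ levels.

\begin{algorithm}[Sample]\label{alg:sample}
The input is a collection of pairwise disjoint cuts, each of value more than $(1+\eps)\tau$. Perform $J$ independent trials of the following.
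\begin{enumerate}
\item Put each input set into one of $q$ groups, independently and uniformly. Let $U_j$ be the union of group $j$. Order $V$ by listing the elements in no input set, and then $U_1,\dots,U_q$.
\item Draw fresh labels and run the walk of every input set.
\item Suppose $X$ is in group $j$ and its walk ends at some $t\notin U_j$ with $d_X(t)\ge h_0$. Then $t$ is a \emph{sample} of $X$, with \emph{key} $(t,j,h)$, where $h$ is the largest level at most $d_X(t)$.
\end{enumerate}
The sets that get the same key $(t,j,h)$ in the same trial form a \emph{class} with \emph{center} $t$.
\end{algorithm}

A class is \emph{sound} if all its pure members lie on the same side as its center. An element is \emph{crossing} if it is a sample of a pure set on the opposite side.

\begin{lemma}\label{lem:sample}
Sample makes $nQ^{O(1)}$ queries and gives each set at most $J$ samples. The expected number of crossing elements is at most $4J(\log n)^{2D}$. With probability at least $1-n^{-3}$, every input set belongs to a sound class.
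\end{lemma}
\begin{proof}
There are at most $n$ input sets, so the first sentence is immediate. The second follows from Lemma~\ref{lem:walk}(2). For the third, fix an input set $X$ and a trial, and let $j$ be the group of $X$. Define $\beta=\beta_{U_j}$ as in Lemma~\ref{lem:window}, with $S=S^*$.

Call $t\notin U_j$ \emph{reliable} if $d_X(t)\ge h_0$ and the largest level $h\le d_X(t)$ satisfies $h>\beta(t)$. If the walk of $X$ ends at a reliable $t$, then the class with key $(t,j,h)$ is sound. Indeed, a pure $X'\subseteq U_j$ on the side opposite to $t$ has $d_{X'}(t)\le\beta(t)<h$, so it cannot have this key.

We now bound the weight of the other elements. Suppose $t\notin U_j$ is not reliable. Then either $d_X(t)<h_0$, or its level $h$ is at most $\beta(t)\le2\tau$. In the latter case $h$ is not the top level, so $d_X(t)\le(1+\eps/3)\beta(t)$. By Lemma~\ref{lem:window} these elements have total weight at most
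\[
nh_0+(1+\eps/3)\,2\tau=(2+\eps)\tau\le(1-\eps/4)\cdot2f(X).
\]
For the weight inside $U_j$, condition on the groups of all input sets other than $X$. Let $Y_i$ be the union of those in group $i$, and let $Y_0$ be the set of elements in no input set. Then $d_X(U_j)=I(X;Y_j\mid Y_0\cup\dots\cup Y_{j-1})$. By \eqref{eq:chain}, these quantities sum to at most $2f(X)$ over $j=1,\dots,q$. So $\E[d_X(U_j)]\le2f(X)/q\le(\eps/8)\cdot2f(X)$.

The reliable elements thus have expected weight at least $(\eps/8)\cdot2f(X)$. By Lemma~\ref{lem:walk}(1), a trial puts $X$ into a sound class with probability at least $\eps/16$. All $J$ trials fail with probability at most $e^{-J\eps/16}\le n^{-4}$. A union bound over the input sets finishes the proof.
\end{proof}

\section{Overlapping star contraction}\label{sec:star}

\begin{theorem}\label{thm:family}
There is an integer $k=Q^{O(1)}$, depending only on $n$ and $\eps$, and an algorithm making $nQ^{O(1)}$ queries with the following properties. Any family $\A$ that it outputs has size $nQ^{O(1)}$. With probability at least $9/10$, it either finds a good cut or outputs a family $\A$ that $S^*$ $k$-respects.
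\end{theorem}

\subsection{The contraction procedure}

We record the merges in a directed graph $H$ whose vertex set contains $V$. Let $R(w)$ be the set of elements of $V$ reachable from the vertex $w$, where every vertex reaches itself. These sets are nonempty and only grow over time. A \emph{root} is a vertex with no incoming arc. We call a vertex $w$ pure or mixed if $R(w)$ is.

\begin{algorithm}[Overlapping star contraction]\label{alg:star}
Start with vertex set $V$ and no arcs. While the number $m$ of roots is at least $2$, perform the following phase.
\begin{enumerate}
\item Let $M$ be a maximal collection of disjoint pairs $\{w,w'\}$ of roots with $R(w)\cap R(w')\ne\emptyset$.
\item If $|M|<m/(2K)$, do the following. Query $R(w)$ for every unpaired root $w$, and run Sample on these sets. Abort if some set has no sample. Then extend $M$ maximally by disjoint pairs $\{w,w'\}$ of unpaired roots such that a sample of $R(w)$ lies in $R(w')$.
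\item If now $|M|\ge m/(2K)$, this is a \emph{join phase}. For each pair in $M$, add a new \emph{join vertex} with arcs to the two members of the pair.
\item Otherwise this is a \emph{star phase}. For each root $w$ that is still unpaired and each sample $t$ of $R(w)$, add the arc $t\to w$. Store the nonempty classes formed by these roots.
\end{enumerate}
\end{algorithm}

The call to Sample is valid. Its input sets are disjoint by the maximality in step~1. There are more than $m-m/K\ge1$ of them, so each is a cut. Each has been queried, so it has value more than $(1+\eps)\tau$ unless we have halted.

\begin{lemma}\label{lem:ancestors}
The graph $H$ stays acyclic and has fewer than $2n$ vertices. There are at most $T=2K\ln n+D$ phases, of which at most $D$ are star phases. Every vertex is reachable from at most $(T+1)(J+1)^D$ vertices.
\end{lemma}
\begin{proof}
A join phase creates no cycle. In a star phase, a sample of an unpaired root $w$ lies outside $R(w)$. By the maximality in step~2, it also lies outside $R(w')$ for every other unpaired root $w'$. So no new arc starts at a vertex that was reachable from an unpaired root. Hence
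\begin{equation}\label{eq:onearc}
\text{every directed walk in $H$ uses at most one arc added in this phase, at most once.}
\end{equation}
In particular $H$ stays acyclic, and it always has a root.

Each join vertex reduces the number of roots by one, so there are fewer than $n$ join vertices. A join phase leaves at most $(1-1/(2K))m$ roots, and a star phase leaves $2|M|<m/K$. Since $K^D\ge n$, the bounds on the number of phases follow.

We claim that after $i$ star phases and $j$ join phases, every vertex $v$ is reachable from at most $(J+1)^i$ roots and at most $(j+1)(J+1)^i$ vertices. A join phase does not increase the number of roots reaching $v$, and it adds at most one ancestor of $v$ for each such root. In a star phase, at most one unpaired root $w$ reaches $v$, because their sets are disjoint and $R(v)\neq\emptyset$. By \eqref{eq:onearc}, a vertex that reaches $v$ after the phase previously reached $v$ or one of the at most $J$ samples of $R(w)$. So both bounds grow by a factor of at most $J+1$.
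\end{proof}

Next we show that few vertices are mixed. Let
\[
\kappa=\big\lceil80\,TJ(\log n)^{2D}\cdot(T+1)(J+1)^D\big\rceil=Q^{O(1)}.
\]

\begin{lemma}\label{lem:mixed}
With probability at least $19/20$, at most $\kappa$ vertices are mixed when the procedure stops.
\end{lemma}
\begin{proof}
Call a vertex a \emph{fault} if it is a crossing element in some star phase, or if it is a join vertex whose children were pure and on opposite sides when it was created.

The children of a fault of the second kind have disjoint sets, so they were paired in step~2. One of their sets thus contains a crossing element. Different pairs from step~2 of one phase have disjoint sets. In each phase the number of new faults is therefore at most the number of crossing elements. By Lemma~\ref{lem:sample} and Markov's inequality, with probability at least $19/20$ there are at most $80\,TJ(\log n)^{2D}$ faults.

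By Lemma~\ref{lem:ancestors} it remains to show that every mixed vertex reaches a fault. We use induction on the phases. A join phase changes no existing set, and a mixed join vertex has a mixed child or is a fault. Suppose that $v$ becomes mixed in a star phase. By \eqref{eq:onearc}, its new set is the union of its old set and the old sets $R(w)$, over the new arcs $t\to w$ with $t$ in its old set. One of these sets $R(w)$ is mixed, or is pure and on the side opposite to $t$. In the first case $w$ reaches a fault by induction. In the second case $t$ is a fault.
\end{proof}

\subsection{The respected family}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Run Algorithm~\ref{alg:star}. By Lemmas~\ref{lem:sample} and~\ref{lem:ancestors} it makes $nQ^{O(1)}$ queries. If it ends with a single root, we build $\A$ without further queries. From now on $R(w)$, pure, and mixed refer to the final graph. Each member of $\A$ has an \emph{owner} in $H$.
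\begin{enumerate}
\item Each element $v$ owns $\{v\}$.
\item A join vertex with children $w,w'$ owns $R(w)$ and $R(w')$.
\item For each stored class, its center owns $c=\lceil4\kappa\ln(200n)\rceil$ independent random sets. Each is the union of the sets $R(w)$ over a random subset of the class, which includes each member $w$ independently with probability $1/(2\kappa)$. Empty sets are discarded.
\end{enumerate}
The third item is the usual random construction of a cover-free family \cite{KS64}.

A vertex belongs to stored classes in at most one phase, so there are at most $2nJ$ stored classes. Thus $|\A|\le3n+2nJc=nQ^{O(1)}$. An element is the center of $O(DJq\,\eps^{-1}\log n)$ stored classes. Hence each vertex owns at most $c'$ sets, for some $c'=Q^{O(1)}$ depending only on $n$ and $\eps$. We take $k=\kappa c'$.

Assume that at most $\kappa$ vertices are mixed, and that in every call to Sample each input set belongs to a sound class. The latter also rules out an abort. Every phase reduces the number of roots, so there are fewer than $n$ calls, and these assumptions fail with probability at most $1/20+n^{-2}$.

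At most $k$ members of $\A$ have a mixed owner. A set owned by $w$ is contained in $R(w)$, so at most $k$ members are mixed. It suffices to show that each $v\in V$ lies in a pure member with a mixed owner.

If the vertex $v$ is mixed, take $\{v\}$. Otherwise, move from $v$ to a pure parent for as long as possible. We reach a pure vertex $w$ with $v\in R(w)$, all of whose parents are mixed. The final root has set $V$ and is mixed, so $w$ stopped being a root in some phase. If this was a join phase, the parent of $w$ owns $R(w)$ and we are done.

If it was a star phase, then $w$ belongs to a stored class that was sound at that time. Its center $t$ is a parent of $w$, and so is mixed. A member of the class that is pure now was also pure then, and hence lies on the same side as $t$. A random union that includes $w$ and no mixed member is therefore a pure set containing $v$. Each of the $c$ unions has this property with probability at least $\frac1{2\kappa}(1-\frac1{2\kappa})^\kappa\ge\frac1{4\kappa}$. By a union bound over the fewer than $2n$ choices of $w$, all the required unions exist except with probability $1/100$.

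The total failure probability is at most $1/20+n^{-2}+1/100<1/10$.
\end{proof}

\section{Finding an approximately minimum cut}\label{sec:search}

Throughout this section $\A$ is a family of $N=nQ^{O(1)}$ nonempty sets, and $k=Q^{O(1)}$.

\begin{theorem}\label{thm:search}
There is an algorithm that, given $\A$ and $k$, makes $nQ^{O(1)}$ queries. If $S^*$ $k$-respects $\A$, it finds a good cut with probability at least $9/10$.
\end{theorem}

\subsection{Preparatory lemmas}

We maintain a graph $G$ on vertex set $\A$, initially without edges. A set $S$ \emph{violates} an edge $\{A,B\}$ if one of $A,B$ is contained in $S$ and the other in $\bar S$. A \emph{candidate} is a set that $k$-respects $\A$ and violates no edge of $G$. A set is \emph{heavy} if its value exceeds $k^2\tau$, and \emph{light} otherwise.

The first lemma deals with heavy candidates. Its counting argument is the subsampling argument of Bodwin and Patel \cite{BP19}.

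\begin{lemma}\label{lem:heavy}
Given a heavy candidate $S$, we can find with $O(k^2)$ queries an edge that $S$ violates and $S^*$ does not. If all edges are added to $G$ in this way, then $G$ never has more than $4kN$ edges.
\end{lemma}
\begin{proof}
Write $S=A_1\cup\dots\cup A_a$ and $\bar S=B_1\cup\dots\cup B_b$ with members of $\A$, where $a+b\le k$. Let $A_{<i}=A_1\cup\dots\cup A_{i-1}$ and $A_i'=A_i\setminus A_{<i}$. Define $B_{<j}$ and $B_j'$ in the same way. By \eqref{eq:chain},
\[
2k^2\tau<2f(S)=\sum_{i,j}I(A_i';B_j'\mid A_{<i}\cup B_{<j}).
\]
We compute all the terms, choose one that exceeds $2\tau$, and return $\{A_i,B_j\}$. Clearly $S$ violates this edge. Consider an ordering that starts with $A_{<i}\cup B_{<j}$, followed by $B_j'$. In this ordering the chosen term equals $d_{A_i'}(B_j')$. If $S^*$ violated the edge, Proposition~\ref{prop:basic}(3) would bound this term by $2\tau$.

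For the second claim, let $S_e$ be the candidate that produced the edge $e$, and let $F_e$ be the set of members of $\A$ that $S_e$ splits. Then $|F_e|\le k$, and $F_e$ contains neither end of $e$. Select each member of $\A$ independently with probability $1/(2k)$. Keep an edge $e$ if both its ends are selected and no member of $F_e$ is. Each edge is kept with probability at least $1/(8k^2)$.

The kept edges form a forest. Otherwise, let $e$ be the most recently added edge of a kept cycle. All vertices of the cycle are selected, so $S_e$ splits none of them. The ends of $e$ lie on opposite sides of $S_e$. So $S_e$ violates another edge of the cycle, which was added earlier. This is impossible because $S_e$ was a candidate.

The number of kept edges is thus at most the number of selected members. Taking expectations gives $|E(G)|/(8k^2)\le N/(2k)$.
\end{proof}

The second lemma finds a sparse linear inequality that excludes many light sets. Fix an element $v_0$. By symmetry we may assume $v_0\notin S^*$. Let $\rho=\eps/(8k^2)$.

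\begin{lemma}\label{lem:separate}
Let $S_1,\dots,S_m$ be light sets of size at most $z$ that all contain an element $s$ and avoid $v_0$. With $zQ^{O(1)}$ queries we can find either a good cut, or a vector $y\in\R^V$ with at most $72k^2z/\eps^2$ nonzero entries such that
\begin{enumerate}
\item $y(S)\le f(S)+\eps\tau/8$ for every $S$ with $|S|\le z$, and
\item $y(S_i)>(1+\eps/8)\tau$ for at least $\rho m$ indices $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x$ be the average of the indicator vectors of the $S_i$, and let $V_\theta=\{v:x(v)\ge\theta\}$. For $\theta\in(0,1]$, the set $V_\theta$ contains $s$ and avoids $v_0$. Order $V$ by non-increasing $x$, and let $g$ be the greedy vector. By (F1),
\begin{equation}\label{eq:lovasz}
\int_0^1f(V_\theta)\,d\theta=\langle g,x\rangle=\frac1m\sum_ig(S_i)\le k^2\tau .
\end{equation}
The entries of $x$ sum to at most $z$, so $|V_{\eps/8}|\le8z/\eps$. Query all nonempty prefixes contained in $V_{\eps/8}$. Unless we find a good cut, $f(V_\theta)>(1+\eps)\tau$ for all $\theta\in[\eps/8,1]$. By \eqref{eq:lovasz} there is $\theta_0\in[\eps/8,\eps/4]$ such that $W=V_{\theta_0}$ has $f(W)\le8k^2\tau/\eps$. Our queries identify such a $W$.

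Let $g'$ be the greedy vector of the ordering obtained by reversing the part after $W$, and put $\bar g=(g+g')/2$. By (F1), $\bar g(S)\le f(S)$ for all $S$, and $\bar g(V)=0$. On $W$ the vector $\bar g$ equals $g$, and these entries are known. For $t\notin W$, let $P$ and $P'$ be the elements of $\overline W$ before and after $t$ in the original ordering. Symmetry of $f$ gives $g'(t)=\partial_t(W\cup P')=-\partial_t(P)$. Hence
\begin{equation}\label{eq:outside}
\bar g(t)=\tfrac12\big(\partial_t(W\cup P)-\partial_t(P)\big)=-\tfrac12d_W(t)\le0\qquad(t\notin W).
\end{equation}
For $\theta\ge\theta_0$ we have $\bar g(V_\theta)=f(V_\theta)$. For $\theta<\theta_0$ we have $\bar g(V_\theta)=-\bar g(V\setminus V_\theta)\ge0$ by \eqref{eq:outside}. Therefore
\begin{equation}\label{eq:mean}
\frac1m\sum_i\bar g(S_i)=\int_0^1\bar g(V_\theta)\,d\theta\ge(1-\eps/4)(1+\eps)\tau\ge(1+\eps/2)\tau .
\end{equation}

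Obtain $y$ from $\bar g$ by setting to zero every entry $t\notin W$ with $d_W(t)<\eps\tau/(4z)$. To find the other entries outside $W$, bisect the ordering recursively, entering only intervals of $d_W$-weight at least $\eps\tau/(4z)$. Since $d_W(V)=2f(W)\le16k^2\tau/\eps$, at most $64k^2z/\eps^2$ disjoint intervals have this weight. This gives the bounds on the number of queries and of nonzero entries.

If $|S|\le z$, then $\bar g(S)\le y(S)\le\bar g(S)+\eps\tau/8$. This proves item~1 and shows that $y(S_i)\le2k^2\tau$ for all $i$. Let $\phi$ be the fraction of indices with $y(S_i)>(1+\eps/8)\tau$. By \eqref{eq:mean}, $2k^2\phi+1+\eps/8\ge1+\eps/2$, and so $\phi\ge\rho$.
\end{proof}

\subsection{Algorithm and correctness}

Let $T'=\lceil(4k/\rho)\ln(2N)\rceil+1$ and $\ell_0=\lceil4\ln(100(4kN+T'))\rceil$. Both are $Q^{O(1)}$. The sample size $\ell=zQ^{O(1)}$ below is chosen in the proof.

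\begin{algorithm}[LocalSearch$(s,z)$]
Let $\F$ be the family of candidates that contain $s$, avoid $v_0$, and have size at most $z$. Repeat the following until $\F$ is empty or step~2 has been run $T'$ times. All draws are uniform and independent.
\begin{enumerate}
\item Draw and query $\ell_0$ members of $\F$. If one of them is heavy, add an edge to $G$ by Lemma~\ref{lem:heavy}, delete from $\F$ the sets that violate it, and start the next repetition.
\item Otherwise, draw and query $\ell$ members of $\F$. If fewer than half are light, end the call. If at least half are light, apply Lemma~\ref{lem:separate} to the light ones. Delete from $\F$ every $S$ with $y(S)>(1+\eps/8)\tau$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
For each $z=1,2,4,\dots,2^{\lceil\log n\rceil}$, choose $\lceil6n/z\rceil$ elements $s$ independently and uniformly, and call LocalSearch$(s,z)$ for each. All calls share the graph $G$.

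\paragraph{Correctness.}
Let $z$ be the least power of two with $z\ge|S^*|$. Then $|S^*|>z/2$, so except with probability $e^{-3}$ some element $s$ chosen for this $z$ lies in $S^*$. Consider the first such call. By Lemmas~\ref{lem:heavy} and~\ref{lem:separate}(1), $S^*$ belongs to $\F$ throughout the call.

Step~1 is run at most $4kN+T'$ times. If more than a quarter of $\F$ is heavy, step~1 draws no heavy set with probability at most $e^{-\ell_0/4}$. Hence, except with probability $1/100$, at least three quarters of $\F$ is light whenever step~2 is run.

Consider a run of step~2, and let $r=\lceil72k^2z/\eps^2\rceil$. Let $\mathcal H$ consist of the subfamily of light members of $\F$, together with all subfamilies $\{S\in\F:y(S)>(1+\eps/8)\tau\}$ where $y$ has at most $r$ nonzero entries. We have $|\F|\le(2N)^k$. Choosing a support and applying (F2) gives
\[
|\mathcal H|\le1+n^r\big((2N)^k+1\big)^{r+1}.
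\]
By (F3) and a union bound, we can choose
\[
\ell=O\big(\rho^{-2}(rk\log(nN)+\log T')\big)=zQ^{O(1)}
\]
so that, except with probability $1/(100T')$, every subfamily in $\mathcal H$ has frequency among the $\ell$ draws within $\rho/4$ of its density in $\F$.

Suppose that none of these exceptional events occurs. Then at least half of the draws are light. Unless we find a good cut, Lemma~\ref{lem:separate}(2) shows that the deleted subfamily has frequency at least $\rho/2$ among the draws. So its density in $\F$ is at least $\rho/4$. After $T'$ runs of step~2 we would have $|\F|\le(2N)^k(1-\rho/4)^{T'}<1$, contradicting $S^*\in\F$. The algorithm therefore finds a good cut with probability at least $1-e^{-3}-2/100>9/10$.

\paragraph{Total number of queries.}
A run of step~1 that adds an edge costs $\ell_0+O(k^2)$ queries. By Lemma~\ref{lem:heavy} there are at most $4kN$ such runs over all calls, for a total of $nQ^{O(1)}$. The remaining work in a call is at most $T'$ runs of each step, which cost $zQ^{O(1)}$ queries. Summing over the $\lceil6n/z\rceil$ calls for each $z$ gives $nQ^{O(1)}$.
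\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorems~\ref{thm:family} and~\ref{thm:search} give a procedure that makes $nQ^{O(1)}$ queries for any $\tau>0$. If $\tau\ge\lambda$, it finds a cut of value at most $(1+\eps)\tau$ with probability at least $4/5$.

Use Lemma~\ref{lem:coarse} to find a cut of value $\nu\in[\lambda,2n\lambda]$. If $\nu=0$, output it. Otherwise run the procedure $\lceil\log n\rceil$ times for each of the $O(\eps^{-1}\log n)$ thresholds $\tau=\nu(1+\eps)^{-i}$ in $[\nu/(2n),\nu]$, and output the best cut seen. One of these thresholds satisfies $\lambda\le\tau<(1+\eps)\lambda$. So with probability at least $1-1/n$ the output has value at most $(1+\eps)^2\lambda$. Replacing $\eps$ by $\eps/3$ gives the ratio $1+\eps$ and changes $\log Q$ by only a constant factor.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
Apply Theorem~\ref{thm:main} with $\eps=1$ to obtain a cut of value $\mu\in[\lambda,2\lambda]$. Apply it again with $\eps=1/(\mu+1)$. The second output has integer value less than $\lambda+1$, so it is a minimum cut.
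\end{proof}

\end{document}
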